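\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\Kapp}{\vec\kappa}
\newcommand{\ee}{\mathbf e}
\newcommand{\ba}{\mathbf a}
\newcommand{\bn}{\mathbf n}
\newcommand{\bp}{\mathbf p}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sech}{sech}

\title{Soliton resolution for the elastic flow\\ of open curves of infinite length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the long-time behaviour of the length-penalized elastic flow for complete open curves of finite energy in $\R^d$. Every solution decomposes into finitely many borderline elasticae that move apart and a transverse displacement that solves the linear heat equation. In the plane the number $N$ of loops is the absolute value of the rotation number. In higher dimensions it is zero for an open and dense set of initial curves. For planar curves, and for space curves with integrable ends, the loops align and their $j$-th gap is $\log\frac{24t}{j(N-j)}+o(1)$. In these cases we obtain a necessary and sufficient condition for convergence of the whole flow. The limit is a line or a borderline elastica according to the parity of $N$.
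\end{abstract}

\section{Introduction}

The $L^2$-gradient flow of the elastic energy with penalized length exists for all times, both for closed curves \cite{DKS} and for clamped open curves \cite{Lin}. The existence proofs give convergence only along sequences of times. Dall'Acqua, Pozzi and Spener \cite{DPS} obtained convergence of the whole flow of clamped curves from a \L ojasiewicz--Simon gradient inequality. The same method applies to closed curves \cite{MP} and to the length-preserving flow \cite{RS}.

Among the settings listed in the introduction of \cite{DPS} is that of curves of infinite length, introduced by Novaga and Okabe \cite{NO}. There the gradient inequality is false, and the asymptotic behaviour has remained open. It is the subject of this paper.

Let $d\ge2$ and fix a unit vector $\ee\in\R^d$. For a curve $f:\R\to\R^d$ parametrized by arc-length $s$, with tangent $T=f_s$ and curvature vector $\Kapp=T_s$, set
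\[
\E(f)=\frac12\int_\R|\Kapp|^2\,ds+\frac12\int_\R|T-\ee|^2\,ds .
\]
The second term is the direction energy of Miura and Rupp \cite{MR}. It equals $\int(1-T\cdot\ee)\,ds$, the length minus a null Lagrangian. Its coefficient has been normalized by scaling. Let $\X$ be the set of curves of finite energy, with the topology given by $T-\ee\in H^1$. We write $f=x\ee+y$ with $y\perp\ee$, and choose the origin of $s$ so that $x(s)-s\to0$ as $s\to-\infty$. The elastic flow is
\begin{equation}\label{flow}
f_t=V+\xi T,\qquad V=-\nabla_s^2\Kapp-\tfrac12|\Kapp|^2\Kapp+\Kapp,\qquad \xi=\int_{-\infty}^s\Kapp\cdot V .
\end{equation}
Here $\nabla_s$ is the normal part of $\partial_s$. The tangential term only preserves the parametrization.

Up to translations, the critical points in $\X$ are the line $s\ee$ and the \emph{borderline elasticae} $s\ee+\ell_n(s)$, where
\[
\ell_n(s)=-2(1+\tanh s)\,\ee+2\sech s\;n,\qquad |n|=1,\quad n\perp\ee .
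\]
A borderline elastica has one loop and energy $8$. The following result was proved for planar curves with decaying ends in \cite{NO}, and in general in \cite{MR}.

\begin{thm}[\cite{NO,MR}]\label{known}
Let $f_0\in\X$ be smooth, with all derivatives of its tangent bounded. Then the elastic flow of $f_0$ exists for all times. After translations and reparametrizations it subconverges, locally smoothly, to a line or a borderline elastica.
\end{thm}

This leaves open whether the limit energy is quantized, how many loops survive, where they go, and whether the flow converges. To state our answers, let $G_t$ be the heat kernel of $\R$ and let
\[
h(t)=G_t*y_0
\]
be the solution of the heat equation that starts from the transverse component of $f_0$. The flow of an arbitrary $f_0\in\X$ is constructed in Proposition~\ref{exist}.

\begin{thm}\label{A}
Let $f$ be the elastic flow of $f_0\in\X$. There are an integer $N\ge0$, positions $z_1(t)<\dots<z_N(t)$ with $z_{j+1}-z_j\to\infty$, and unit vectors $n_j(t)\perp\ee$ such that
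\[
f(t,s)=s\ee+h(t,s)+\sum_{j=1}^N\ell_{n_j(t)}\big(s-z_j(t)\big)+r(t,s),
\]
where $\|r(t)\|_{L^\infty(\R)}+\|r_s(t)\|_{H^l(\R)}\to0$ as $t\to\infty$, for every $l$. In particular $\E(f(t))\to8N$.
\end{thm}

\begin{thm}\label{B}
Assume in addition that $d=2$ or that $y_0'\in L^1$. Then all the $n_j(t)$ converge to the same vector, the sum $z_1+\dots+z_N$ converges, and
\[
z_{j+1}(t)-z_j(t)=\log\frac{24\,t}{j(N-j)}+o(1),\qquad 1\le j<N .
\]
If $d=2$, then $N$ is the absolute value of the rotation number of $f_0$.
\end{thm}

\begin{corol}\label{C}
Under the assumptions of Theorem~\ref{B}, $f(t)$ converges locally smoothly if and only if $h(t,0)$ converges. The limit is a line if $N$ is even and a borderline elastica if $N$ is odd. If the ends of $f_0$ are asymptotic to lines $\R\ee+y_\pm$, the flow converges and the axis of its limit is $\R\ee+\frac12(y_++y_-)$. There are smooth bounded planar graphs of finite energy whose flow accumulates at a continuum of lines.
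\end{corol}

Since planar curves stay planar, every $N$ occurs in every dimension. Outside the plane, however, loops survive only exceptionally.

\begin{thm}\label{D}
If $d\ge3$, the initial curves with $N=0$ form an open and dense subset of $\X$.
\end{thm}

For $d\ge3$ some assumption on the ends is needed in Theorem~\ref{B}: otherwise the plane of a loop can fail to converge (Remark~\ref{drag}). We do not determine the gaps in that case.

The main difficulty is the absence of a spectral gap. For a fixed bump function $\varphi$, the graph of $\eps R^{1/2}\varphi(x/R)$ has energy comparable to $\eps^2$, while $\|V\|_{L^2}=O(\eps/R)$. So no \L ojasiewicz--Simon inequality holds in $\X$, even at the line. We use that the dissipation nevertheless controls the distance of the \emph{curvature} from a sum of solitons. The balance of forces and torques along the curve then gives extra decay of $\|V\|_{L^\infty}$ and an approximate heat equation for the axis of the curve. From these we derive a time-dependent gradient inequality, Theorem~\ref{grad}, which takes the place of the one in \cite{DPS}.

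Several tools come from elsewhere. The curvature equation in a parallel frame is as in \cite{LP}. Modulation and reduction to a system of Toda type were used for semilinear wave equations by Merle and Zaag \cite{MZ} and by C\^ote, Martel and Yuan \cite{CMY}, whose results are the model for Theorem~\ref{B}. Relaxation to one kink without a spectral gap is treated in \cite{OW} for the Cahn--Hilliard equation. Graphs moving by curve shortening are compared with the heat equation in \cite{NT}. We also use logarithmic convexity \cite{AN} and the invariant cones familiar from stable manifold theory \cite{Henry}. Theorem~\ref{known} is not used in the proofs.

Section~\ref{s2} fixes the notation. In Section~\ref{s3} we decompose the curvature, and in Section~\ref{s4} we estimate the velocity. Theorems~\ref{A}, \ref{B} and \ref{D} are proved in Sections~\ref{s5}, \ref{s6} and \ref{s7}. The Appendix contains the technical proofs.

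\section{Notation}\label{s2}

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and scalar product of $L^2(\R)$, and $\|\cdot\|_p$ for the $L^p$-norm. A prime means $\partial_s$ and a dot means $d/dt$. Positive constants $c,C$ may depend on the solution but not on $t$. For vectors we put $a\wedge b=ab^\top-ba^\top$, and $\Pi_\omega=I-\omega\omega^\top$ if $|\omega|=1$. A vector $a\in\R^d$ is split as $a^x\ee+a^y$ with $a^y\perp\ee$.

Let $M$ be a parallel normal frame. Thus $(T,M)$ is an orthogonal $d\times d$ matrix and
\begin{equation}\label{frames}
T_s=Mk,\qquad M_s=-Tk^\top,\qquad k:\R\to\R^{d-1}.
\end{equation}
Then $V=Mv$, where $v=v(k)$ and its linearization are
\[
v(k)=-k''+k-\tfrac12|k|^2k,\qquad L_ku=-u''+u-\tfrac12|k|^2u-(k\cdot u)k .
\]
Define
\begin{gather*}
\xi_k[u]=\int_{-\infty}^sk\cdot u,\qquad \Omega_k[u]=\int_{-\infty}^sk'\wedge u,\\
R_ku=u''+|k|^2u+\xi_k[u]\,k'+\Omega_k[u]\,k .
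\end{gather*}
For $k,\bar k$ bounded in $H^1$ we have $\|(R_k-R_{\bar k})u\|\le C\|k-\bar k\|_{H^1}\|u\|$.

Along the flow,
\begin{equation}\label{framet}
T_t=M(v'+\xi k),\qquad M_t=-T(v'+\xi k)^\top-MA
\end{equation}
with a skew matrix $A$. The compatibility conditions of \eqref{frames} and \eqref{framet} are $A'=v'\wedge k$ and $k_t=(v'+\xi k)'+Ak$. After a time-dependent rotation of $M$ they become
\begin{equation}\label{keq}
A=\Omega_k[v]+v\wedge k,\qquad k_t=R_kv(k).
\end{equation}

\begin{prop}\label{exist}
For $f_0\in\X$ there is a solution of \eqref{flow} and \eqref{frames}--\eqref{keq} such that $T-\ee\in C([0,\infty);H^1)\cap C^\infty((0,\infty);H^l)$ for all $l$, and $f(t)-f_0\to0$ uniformly as $t\downarrow0$. It has the following properties.
\begin{enumerate}
\item $\frac d{dt}\E(f)=-\|v\|^2$ and $x(t,s)=s-\frac12\int_{-\infty}^s|T-\ee|^2$.
\item $\|k\|_{H^l}\le C_l$ for $t\ge1$, and $\|v\|_{H^1}+\|v\|_{W^{1,\infty}}\le Ct^{-9/10}$ for $t\le1$. The constants depend only on $l$ and on a bound for $\E(f_0)$.
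\item For $t>0$, $k(t)\in H^l$ depends smoothly on $k(0)\in L^2$, and $\E(f(t))$ depends continuously on $f_0\in\X$.
\end{enumerate}
If $T_0-\ee$ lies in every $H^l$, then $T-\ee\in C^\infty([0,\infty);H^l)$ for all $l$, and the solution is unique in this class.
\end{prop}

The proof is in Appendix~\ref{a1}. Throughout we use the abbreviations
\[
m=\|v\|,\qquad \mu=\|v\|_{H^4},\qquad D(t)=\int_t^\infty m^2 .
\]
For $t\ge1$ the function $m^2$ is Lipschitz, so $m^4\le CD$. By interpolation
\begin{equation}\label{small}
\mu\le Cm^{1/2}\le CD^{1/8}\to0 .
\end{equation}

The \emph{force} along the curve is $F=(1-\frac12|k|^2)T-Mk'$. Direct computation gives
\begin{equation}\label{force}
\begin{gathered}
F_s=V,\qquad (T\wedge\Kapp)_s=-T\wedge F,\\
|F|^2-1=|k'|^2-|k|^2+\tfrac14|k|^4=-2\int_{-\infty}^sk'\cdot v .
\end{gathered}
\end{equation}
Put $P=F-\ee$. It is bounded in $L^2$ for $t\ge1$, and $P^x_s=V\cdot(\ee-T)$. Hence
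\begin{equation}\label{P}
\|P\|_\infty\le C\|P\|^{1/2}m^{1/2}\le Cm^{1/2}\quad(t\ge1),\qquad \|P^x\|_\infty\le Cm\quad(t>0).
\end{equation}

Finally let $Q=2\sech$. We have $Q''=Q-\frac12Q^3$, $Q'^2=Q^2-\frac14Q^4$, and
\begin{equation}\label{ints}
\int Q=2\pi,\qquad\int Q^2=8,\qquad\int Q'^2=\frac83,\qquad\int Q^3e^{\pm s}=16 .
\end{equation}

\section{Decomposition of the curvature}\label{s3}

A \emph{chain} is a function $K=\sum_{j=1}^N\omega_jQ_j$, where $Q_j=Q(\cdot-z_j)$, $z_1<\dots<z_N$, and the $\omega_j\in\R^{d-1}$ are unit vectors. For $1\le j<N$ let $q_j=e^{z_j-z_{j+1}}$ and $c_j=\omega_j\cdot\omega_{j+1}$. Put $q_0=q_N=0$, $q=\sum q_j$, and
\begin{equation}\label{alpha}
\alpha_j=12(c_jq_j-c_{j-1}q_{j-1}),\qquad
\eta_j=-4\Pi_{\omega_j}(q_j\omega_{j+1}+q_{j-1}\omega_{j-1}).
\end{equation}
Since $c_j^2+|\Pi_{\omega_j}\omega_{j+1}|^2=1$, we have $q_j\le C(|\alpha_j|+|\eta_j|+q_{j-1})$. Therefore
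\begin{equation}\label{lower}
\sum_j(\alpha_j^2+|\eta_j|^2)\ge cq^2 .
\end{equation}
Let $\pi_j$ be the $L^2$-orthogonal projection onto
\[
Z_j=\{\alpha\omega_jQ_j'+\eta Q_j:\ \alpha\in\R,\ \eta\perp\omega_j\}.
\]
It is also defined on $L^\infty$.

\begin{lemma}\label{compact}
Let $k_i$ be bounded in $H^2$ with $\|v(k_i)\|\to0$. Along a subsequence there are chains $K_i$, with $N$ fixed and $q\to0$, such that $\|k_i-K_i\|_{H^2}\to0$.
\end{lemma}

\begin{proof}
A nonzero $H^2$-solution of $v(k)=0$ satisfies $|k'|^2=|k|^2-\frac14|k|^4$ and $k\wedge k'=0$. At a maximum of $|k|$ we thus have $k'=0$ and $|k|=2$, so $k$ is a translate of some $\omega Q$.

Every weak limit of translates of $k_i$ solves $v(k)=0$. Start with $K_i=0$. If $g_i=k_i-K_i$ does not tend to zero uniformly, translate to points where $|g_i|\ge c$ and add the resulting limit to the chain. These points move away from the centres already chosen. Each step accounts for an amount $8$ of $\|k_i\|^2$, so the process stops. Then
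\[
|(1-\partial_s^2)g_i|\le|v(k_i)|+C\Big(|g_i|^3+|g_i|\sum_jQ_j^2+\sum_{j\ne l}Q_jQ_l\Big),
\]
and the right-hand side tends to zero in $L^2$.
\end{proof}

\begin{lemma}\label{inv}
Fix $N$ and $p\in\{2,\infty\}$. For all chains with $q$ small,
\[
\|u\|_{W^{2,p}}\le C\Big(\|L_Ku\|_p+\sum_j\|\pi_ju\|\Big).
\]
\end{lemma}

\begin{proof}
The operator $L_{\omega Q}$ acts as $-\partial_s^2+1-\frac32Q^2$ on the component along $\omega$, and as $-\partial_s^2+1-\frac12Q^2$ on the others. These annihilate $Q'$ and $Q$ respectively, and their other solutions are unbounded. So the bounded kernel of $L_{\omega_jQ_j}$ is $Z_j$.

If the estimate fails, there is a sequence with $q\to0$ and $\|u\|_{W^{2,p}}=1$ along which the right-hand side tends to zero. Any local limit of $u(\cdot+z_j)$ lies in the kernel and is orthogonal to it, so it vanishes. Hence $\|Q_j^2u\|_p\to0$ for each $j$. This gives $\|(1-\partial_s^2)u\|_p\to0$, a contradiction.
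\end{proof}

From now on, estimates along the flow are meant for large $t$ unless we say otherwise.

\begin{prop}\label{dec}
There is a chain $K(t)$, smooth in $t$ and with $N$ constant, such that $g=k-K$ satisfies $\pi_jg=0$ for all $j$, and
\begin{gather}
\|g\|_{H^2}+q\le Cm,\label{gq}\\
\pi_jv=\alpha_j\omega_jQ_j'+\eta_jQ_j+O(m^2+q^{3/2}).\label{proj}
\end{gather}
\end{prop}

\begin{proof}
By Lemma~\ref{compact} and continuity, $\|k(t)\|^2\to8N$ for an integer $N$, and $k(t)$ is $o(1)$-close to a chain with $N$ terms and $q=o(1)$. The spaces $Z_j$ are almost orthogonal and span the tangent space of the family of chains. The implicit function theorem therefore gives locally unique, and hence smooth, parameters with $\pi_jg=0$ and $\|g\|_{H^2}+q\to0$.

We have $v=v(K)+L_Kg+O(|g|^2)$ and $v(K)=-\frac12(|K|^2K-\sum\omega_iQ_i^3)$. For $i\ne j$,
\[
Q_iQ_j\le Cq,\qquad\|Q_iQ_j\|^2\le Cq^2|\log q| .
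\]
So $\|v(K)\|\le Cq$, and Lemma~\ref{inv} gives $\|g\|_{H^2}\le C(m+q)$. For $\zeta\in Z_j$ of norm one we also get $\|L_K\zeta\|\le Cq$, and thus $|\langle L_Kg,\zeta\rangle|\le Cq\|g\|$.

In $\langle v(K),\zeta\rangle$, a product of four profiles in which no index occurs three times contributes $O(q^2|\log q|)$. Therefore
\[
\langle v(K),\zeta\rangle=-\sum_{i\ne j}\int Q_j^2Q_i\,\big(\tfrac12\omega_i+(\omega_i\cdot\omega_j)\omega_j\big)\cdot\zeta+O(q^{3/2}).
\]
The terms with $|i-j|>1$ are $O(q^2)$. Since $|Q(s)-4e^s|\le Ce^{2s}$, \eqref{ints} gives
\[
\int Q_j^3Q_{j+1}=64q_j+O(q^2),\qquad\int Q_j^2Q_j'Q_{j+1}=-\tfrac{64}3q_j+O(q^2).
\]
With $Q_{j-1}$ in place of $Q_{j+1}$ the main terms are $64q_{j-1}$ and $\frac{64}3q_{j-1}$. This proves \eqref{proj}. Together with \eqref{lower} it gives $q\le Cm$, and \eqref{gq} follows.
\end{proof}

We now attach a borderline elastica to each $z_j$. Put
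\begin{gather*}
\ba_j=-T(z_j),\qquad\bn_j=-M(z_j)\omega_j,\qquad\bp_j=f(z_j)-2\bn_j,\\
b_j=\bp_j+X(\sigma)\ba_j+Q(\sigma)\bn_j,\qquad\sigma=s-z_j,\qquad X(\sigma)=\sigma-2\tanh\sigma .
\end{gather*}
This is the curve with curvature $\omega_jQ_j$ whose position and frame $(T_j,M_j)$ agree with those of $f$ at $z_j$. If $\Pi_j$ is the projection onto $\{\ba_j,\bn_j\}^\perp$, then
\begin{equation}\label{Mj}
M_j\omega_j=-Q'\ba_j+X'\bn_j,\qquad\Pi_jM_j=M(z_j)\Pi_{\omega_j}.
\end{equation}
By \eqref{frames} the two frames differ at $s$ by at most $C\big|\int_{z_j}^s|k-\omega_jQ_j|\big|$. This is at most $Cm|\sigma|^{1/2}+C\min(1,qe^{|\sigma|})$, so
\begin{equation}\label{osc}
|f-b_j|+|T-T_j|+|M-M_j|\le C(m+q^{3/4})e^{3|\sigma|/4}.
\end{equation}
Moreover $F(z_j)=\ba_j+O(m)$ by \eqref{gq}, and \eqref{P} gives
\begin{equation}\label{tilt}
|\ba_j-\ee|\le Cm^{1/2}.
\end{equation}

\section{Decay of the velocity}\label{s4}

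The energy identity gives $m\in L^2$ in time. For the comparison with the heat equation we need $\|v\|_{W^{1,\infty}}\in L^p$ for some $p<2$. We start from the following identity, proved in Appendix~\ref{a2}.

\begin{lemma}\label{J}
There is a symmetric operator $J_k$ such that
\[
L_kR_ku=-J_ku+\xi_k[u]v'+\Omega_k[u]v+(v\wedge k)u,\qquad v=v(k).
\]
It differs from $\partial_s^4-\partial_s^2$ by a differential operator of order two whose coefficients are polynomials in $k,k',k''$, affine in $k''$ and without constant term.
\end{lemma}

Along the flow we write $J=J_k$. Then
\begin{equation}\label{veq}
v_t=-Jv+\xi v'+Av,\qquad\|\xi v'+Av\|\le Cm\mu .
\end{equation}
Since $\|k_t\|_{H^2}\le C\mu$, we have $\|\dot Ju\|\le C\mu\|u\|_{H^4}$. By ellipticity $\mu\le C(\|Jv\|+m)$. Put
\[
\nu=\|Jv\|+m\mu,\qquad w=\mu^{3/4}\nu^{1/4},
\]
so that $\nu\le C\mu$ and $cm^2\le w\le C\mu$. If $v$ vanishes at some time, the flow is stationary afterwards and the estimates of this section are trivial. We may thus assume $m>0$.

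\begin{lemma}\label{tail}
We have $\int_t^\infty(\mu^2+w^{16/9})\le C\big(t^{-1/2}+D(t/2)\big)$.
\end{lemma}

\begin{proof}
Let $\Gamma=\langle Jv,v\rangle/m$ and $S=\|Jv\|^2/m$. By \eqref{veq},
\[
\dot\Gamma=-2S+\frac{\langle Jv,v\rangle^2}{m^3}+O(\mu^2)\le-S+C\mu^2\le-\tfrac12S+Cm^2,
\]
because $\mu^2\le C(mS+m^2)$ and $m\to0$. As $|\Gamma|\le C\mu\to0$, we get $\int_\tau^\infty S\le C(\mu(\tau)+D(\tau))$. In particular $\mu\in L^2$, so we can choose $\tau\in[t/2,t]$ with $\mu(\tau)\le Ct^{-1/2}$. Finally Young's inequality gives $\|Jv\|^{4/3}\le S+m^2$ and $w^{16/9}\le\mu^2+\nu^{4/3}\le C(S+m^2)$.
\end{proof}

\begin{lemma}\label{torque}
We have $\|L_kv\|_\infty\le Cw$.
\end{lemma}

\begin{proof}
Consider $W=f_t\wedge F+(T\wedge\Kapp)_t$. By \eqref{force} the terms containing $\xi$ cancel, and
\[
W=V\wedge F+\nabla_sV\wedge\Kapp+T\wedge\big(\nabla_s^2V+(k\cdot v)\Kapp\big).
\]
Thus $\|W\|\le C\mu$ and $WT=ML_kv$. Again by \eqref{force},
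\[
W_s=\xi\,T\wedge V-T\wedge F_t,\qquad\|F_{ts}\|=\|V_t\|\le C\nu,\qquad\|F\cdot F_t\|_\infty\le C\nu .
\]
Fix $s_0$ and put $a=F_t(s_0)$. Since $F\to\ee$ uniformly, the last bound gives $|a|\le C(|\ee\wedge a|+\nu)$. For $\rho\ge1$ and $|s-s_0|\le\rho$ we integrate $W_s$, using $\|T-\ee\|\le C$, and find
\[
W(s)=W(s_0)-(s-s_0)\,\ee\wedge a+O(\rho^{1/2}|a|+\rho^{3/2}\nu).
\]
Averaging over $[s_0-\rho,s_0]$ and over $[s_0,s_0+\rho]$ gives
\[
|W(s_0)|+\rho|\ee\wedge a|\le C\big(\rho^{-1/2}\mu+\rho^{3/2}\nu+\rho^{1/2}|\ee\wedge a|\big).
\]
Take for $\rho$ a large fixed multiple of $(\mu/\nu)^{1/2}$. The last term is absorbed, and $|W(s_0)|\le Cw$.
\end{proof}

\begin{prop}\label{Lp}
We have $|\dot z_j|\le Cm$ and
\begin{equation}\label{speeds}
\|v\|_{W^{1,\infty}}+|\dot z_j|+|\dot\ba_j|+|\dot\bn_j|+|\dot\bp_j|\le C(w+q).
\end{equation}
Moreover $w+q\in L^p$ in time for some $p<2$.
\end{prop}

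\begin{proof}
By Lemma~\ref{torque} and \eqref{gq}, $\|L_Kv\|_\infty\le Cw$. Lemma~\ref{inv} and \eqref{proj} then give
\begin{equation}\label{vexp}
\Big\|v-\sum_j(\alpha_j\omega_jQ_j'+\eta_jQ_j)\Big\|_{W^{2,\infty}}\le Cw+o(q).
\end{equation}
Differentiating $\pi_jg=0$ and using \eqref{keq}, we obtain
\[
-\dot z_j\omega_jQ_j'+\dot\omega_jQ_j=\pi_jR_Kv+O(m^2)+o(1)\sum_i(|\dot z_i|+|\dot\omega_i|).
\]
The operator $\pi_jR_K$ is bounded on $L^2$ and on $L^\infty$. In particular $|\dot z_j|\le Cm$. For $\zeta=\alpha\omega Q'+\eta Q$ with $\eta\perp\omega$ we have $\xi_{\omega Q}[\zeta]=\frac\alpha2Q^2$ and $\Omega_{\omega Q}[\zeta]=\frac12Q^2\omega\wedge\eta$, whence $R_{\omega Q}\zeta=\zeta$. Both primitives decay at infinity, so $\|R_K\zeta-\zeta\|=o(\|\zeta\|)$ for $\zeta\in Z_i$. With \eqref{vexp} this yields
\[
\dot z_j=-\alpha_j+O(w)+o(q),\qquad\dot\omega_j=\eta_j+O(w)+o(q).
\]
Since $\|\xi\|_\infty+\|A\|_\infty\le C(\|v\|_\infty+m^2)$, \eqref{speeds} follows from \eqref{flow} and \eqref{framet}.

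By Lemma~\ref{tail}, $w\in L^p$ for $p\ge\frac{16}9$. If $N\le1$, then $q=0$. Otherwise let $U=\sum c_jq_j$. By \eqref{lower},
\begin{equation}\label{U}
\dot U=\sum_j\big(\tfrac1{12}\alpha_j\dot z_j-\tfrac14\eta_j\cdot\dot\omega_j\big)\le-cq^2+Cqw .
\end{equation}
Also $|U|\le q$ and $|\dot q|\le Cq(q+w)$. For $p<2$ close to $2$ we deduce $\frac d{dt}(q^{p-2}U)\le-cq^p+Cw^p$. As $q^{p-2}U$ is bounded, $q\in L^p$.
\end{proof}

\section{A gradient inequality and proof of the resolution}\label{s5}

\subsection{The heat equation for the axis}

Put $Y=y-(x_sy_{ss}-x_{ss}y_s)$. On a borderline elastica $Y$ is constant and gives the position of the axis. By \eqref{force},
\begin{equation}\label{Ys}
Y_s=x_sF^y-P^xy_s .
\end{equation}
For a Schwartz function $\phi$ define $I_t(\phi)=\int\phi(x)\,Y\,x_s\,ds$. Since $|x-s|\le\E(f_0)$, any function $\psi$ satisfies $\|\psi\circ x-\psi\|\le C\|\psi'\|$. We use this for $\phi$, $y$ and $F^y$, together with $\int\phi(x)\psi(x)x_s\,ds=\int\phi\psi$. With \eqref{Ys} and \eqref{P} we get, for all $t>0$,
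\begin{equation}\label{Icomp}
\Big|I_t(\phi)-\int\phi y\Big|\le C\|\phi\|_{H^1},\qquad
\Big|I_t(\phi')+\int\phi F^y\Big|\le Cm\|\phi\|_{H^1}.
\end{equation}

\begin{lemma}\label{heat}
For $t>0$ and every Schwartz function $\psi$,
\begin{multline*}
\Big|I_t(\psi)-\int\psi\,h(t)\Big|\le C\|G_t*\psi\|_{H^1}\\
+C\int_0^t\Big(\|G_{t-\tau}*\psi\|_\infty\|v(\tau)\|_{W^{1,\infty}}+\|G_{t-\tau}*\psi'\|_{H^1}\|v(\tau)\|_{H^1}\Big)d\tau .
\end{multline*}
\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{weak}
\Big|\frac d{dt}I_t(\phi)-I_t(\phi'')\Big|\le C\big(\|\phi\|_\infty\|v\|_{W^{1,\infty}}+\|\phi'\|_{H^1}\|v\|_{H^1}\big).
\end{equation}
A normal vector $a$ satisfies $|a^x|\le|a||T-\ee|$. Hence
\begin{align*}
\frac d{dt}\int\phi(x)\,y\,x_s&=\int\phi(x)(V^yx_s-V^xy_s)\\
&=\int\phi(x)V^y+O(\|\phi\|_\infty\|v\|_\infty).
\end{align*}
By $V=F_s$, \eqref{Ys} and \eqref{P}, the last integral equals $I_t(\phi'')+O(m\|\phi'\|_{H^1})$.

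The remaining part of $I_t(\phi)$ is minus the integral of the one-form $\phi(x)\vartheta$ along $s\mapsto(x,T)$, where
\[
\vartheta=(T^x)^2dT^y-T^xT^ydT^x,\qquad d\vartheta=3T^x\,dT^x\wedge dT^y .
\]
Tangential motion does not change this integral. Its time derivative is therefore
\[
\int\phi'(x)\big(V^x\vartheta(\Kapp)-x_s\vartheta(\nabla_sV)\big)+\phi(x)\,d\vartheta(\nabla_sV,\Kapp)\,ds .
\]
Since $|d\vartheta(\nabla_sV,\Kapp)|\le C|T-\ee||k||v'|$, this proves \eqref{weak}.

Now integrate the derivative of $\tau\mapsto I_\tau(G_{t-\tau}*\psi)$ over $(0,t)$, and use \eqref{Icomp} as $\tau\downarrow0$.
\end{proof}

Take $\psi=G_1(s_0-\cdot)$. Then $I_t(\psi)=Y(s_0)+O(m^{1/2})$, because $\|Y_s\|_\infty\le Cm^{1/2}$. Also $\|h(t+1)-h(t)\|_\infty\le Ct^{-3/4}$, because $y_0'\in L^2$. Therefore
\begin{multline}\label{Yh}
\|Y(t)-h(t)\|_\infty\le C(m^{1/2}+t^{-1/4})\\
+C\int_0^t\Big(\frac{\|v(\tau)\|_{W^{1,\infty}}}{(1+t-\tau)^{1/2}}+\frac{\|v(\tau)\|_{H^1}}{(1+t-\tau)^{3/4}}\Big)d\tau .
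\end{multline}

\subsection{The gradient inequality}

\begin{thm}\label{grad}
For large $t$,
\[
|\E(f(t))-8N|\le t\,\|V(t)\|^2+C\|h_s(t)\|^2+Ct^{-1/2}.
\]
\end{thm}

\begin{proof}
We have $\E(f)=\|k\|^2+\int P\cdot T$. Use the identities
\[
P\cdot F=\tfrac12|P|^2+\tfrac12(|F|^2-1),\qquad T-F=\Kapp_s+\tfrac32|k|^2T .
\]
By \eqref{gq} and \eqref{force}, both $\|k\|^2-8N$ and $\int(|F|^2-1)$ are $O(m+q|\log q|)$. Further $\int P\cdot\Kapp_s=O(m)$ and $\|P\|_\infty\le C(\|P\|^2+m^{2/3})$. Finally $P^x=\frac12(|F|^2-1-|P|^2)$ is bounded in $L^1$, so $\|P^x\|^2\le Cm$. Hence
\[
|\E(f)-8N|\le C(\|F^y\|^2+m^{2/3}).
\]

Fix $\eps\in(0,1)$ and let $\Lambda=\eps t\ge1$. Apply Lemma~\ref{heat} to $\psi=(G_\Lambda*\zeta)'$ with $\|\zeta\|=1$. The norms of the test function in the time integral are $O(\Lambda^{-3/4})$. Since $\mu\in L^2(1,\infty)$, the norms of $v$ have integral $O(t^{1/2})$. With \eqref{Icomp} and duality we obtain
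\[
\|G_\Lambda*F^y\|\le C\|h_s\|+C_\eps t^{-1/4}+Cm .
\]
Moreover $\|F^y-G_\Lambda*F^y\|\le C\Lambda^{1/2}m$ and $m^{2/3}\le\eps tm^2+C_\eps t^{-1/2}$. Choosing $\eps$ small gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Since $m\in L^2$, we have $\liminf tm^2=0$. Also $\|h_s(t)\|_{H^l}\to0$ for every $l$. Theorem~\ref{grad} and the monotonicity of the energy give $\E(f(t))\to8N$.

Let $n_j=\bn_j^y/|\bn_j^y|$. By \eqref{gq}, \eqref{osc} and \eqref{tilt}, the function
\[
T-\ee-\sum_j\ell_{n_j}'(\cdot-z_j)
\]
tends to zero in $H^1(z_j-R,z_j+R)$ for each $j$ and $R$. The energy in these intervals tends to $8N-O(e^{-2R})$, so the energy outside them is at most $Ce^{-2R}+o(1)$. The convergence thus holds in $H^1(\R)$, and by interpolation in every $H^l$. This is the claim for $r_s$.

The formula for $x$ in Proposition~\ref{exist} now gives $\|r^x\|_\infty\to0$. The definition of $Y$ gives $\|y-Y-\sum Q_jn_j\|_\infty\to0$. It remains to see that the right-hand side of \eqref{Yh} tends to zero. Any bounded interval of times $\tau$ contributes $o(1)$. For large $\tau$ we use H\"older's inequality. The first kernel lies in $L^{p/(p-1)}$, with $p<2$ from Proposition~\ref{Lp}, and the second lies in $L^2$. So these times contribute at most a constant times the tails of $\|w+q\|_{L^p}$ and $\|\mu\|_{L^2}$, which are arbitrarily small.
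\end{proof}

\section{Motion of the loops and convergence to elastica}\label{s6}

The error $w$ in the proof of Proposition~\ref{Lp} is too large to determine the positions $z_j$. We now extract its time derivatives. Put $\theta=t^{-1/5}+m^{1/2}$, so that $\theta\to0$ and $\int^\infty\theta\,dt/t<\infty$. We write $a\simeq b$ if
\begin{equation}\label{simeq}
a-b=\dot\beta+O(\theta q)+\gamma\qquad\text{with }|\beta|\le C\theta\text{ and }\gamma\text{ integrable in time}.
\end{equation}
Every term of size $O(\mu^2+q^{3/2})$ is $\simeq0$.

\begin{lemma}\label{mod}
Let $\tau_j=\dot\ba_j\cdot\bn_j$. With an absolute constant $C_0$,
\[
\dot z_j\simeq-\alpha_j+C_0\tau_j,\qquad
\dot\bn_j+\tau_j\ba_j\simeq M(z_j)\eta_j-\frac\pi4\Pi_j\dot\bp_j .
\]
\end{lemma}

\begin{proof}
Let $\Psi$ be either $Q(\sigma)\Pi_j$ or $\psi(\sigma)(M_j\omega_j)^\top$, where $\psi$ is one of $Q'$, $Q$, $Q1_{\{\sigma<0\}}$. Away from $\sigma=0$ we have $|\Psi_t|\le C\mu e^{-|\sigma|}$, and $f=b_j$ at $\sigma=0$. By \eqref{osc},
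\[
\int\Psi f_t-\int\Psi\,\partial_tb_j=\frac d{dt}\int\Psi(f-b_j)+O\big(\mu(m+q^{3/4})\big)\simeq0 .
\]
With an error of the same size we may replace $f_t=Mv+\xi T$ by $M_jv+\xi T_j$. Put $a_j=\dot\bp_j\cdot\ba_j$. From \eqref{Mj} we get
\[
\int\psi\;\omega_j\cdot v\simeq\int\psi\,\Big(-a_jQ'+(\dot\bp_j\cdot\bn_j)X'+\tau_j(XX'+QQ')\Big).
\]
Use parity, $QX'=Q''$ and \eqref{proj}. With absolute constants $C_1,C_2$, the three choices of $\psi$ give
\begin{gather*}
\alpha_j\simeq-a_j+C_1\tau_j,\qquad\int Q_j\,\omega_j\cdot v\simeq0,\\
\int_{-\infty}^{z_j}Q_j\,\omega_j\cdot v\simeq-2a_j+C_2\tau_j .
\end{gather*}
By \eqref{gq},
\[
\xi(z_j)=\sum_{i<j}\int Q_i\,\omega_i\cdot v+\int_{-\infty}^{z_j}Q_j\,\omega_j\cdot v+O(m^2)\simeq-2a_j+C_2\tau_j .
\]
Differentiating $f(t,z_j)=\bp_j+2\bn_j$ and multiplying by $T(z_j)=-\ba_j$ gives $\xi(z_j)+\dot z_j=-a_j+2\tau_j$. The first claim follows.

The choice $\Psi=Q\Pi_j$ gives $8M(z_j)\eta_j\simeq\Pi_j(2\pi\dot\bp_j+8\dot\bn_j)$, by \eqref{proj}, \eqref{Mj} and \eqref{ints}. Since $\Pi_j\dot\bn_j=\dot\bn_j+\tau_j\ba_j$, this is the second claim.
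\end{proof}

Let $\alpha_j(\bn)$ and $\eta_j(\bn)$ be defined by \eqref{alpha} with the vectors $\bn_i$ in place of the $\omega_i$.

\begin{prop}\label{space}
If $\|h_s(t)\|\le Ct^{-1/4}$, then
\[
\dot z_j\simeq-\alpha_j(\bn),\qquad\dot\bn_j\simeq\eta_j(\bn)-\frac\pi4\Pi_jh_t(t,0).
\]
\end{prop}

\begin{proof}
We know that $D=\E(f)-8N$. Theorem~\ref{grad} gives $\frac d{dt}(tD)\le Ct^{-1/2}$, so $D\le Ct^{-1/2}$. By Lemma~\ref{tail} and H\"older's inequality,
\[
\int_t^{2t}\mu\le Ct^{1/4},\qquad\int_t^{2t}\mu^{3/2}\le Ct^{-1/8},\qquad\int_t^{2t}w\le Ct^{5/32}.
\]
Thus $\mu^{3/2}$ and $\theta w$ are integrable, and $|z_j|\le Ct^{1/4}$. By \eqref{tilt}, $\tau_j=\frac d{dt}((\ba_j-\ee)\cdot\bn_j)+O(\mu^{3/2})\simeq0$. In the same way $\tau_j\ba_j\simeq0$ and $\Pi_j\dot\bp_j\simeq\Pi_j\dot\bp_j^y$.

Split the integral in \eqref{Yh} at $t/2$, and use the Cauchy--Schwarz inequality on the second part. This bounds it by $Ct^{-1/4}(\log t)^{1/2}$, so $\|Y-h\|_\infty\le C\theta$. We also have $Y(z_j)=\bp_j^y+O(m^{1/2})$ and $\|h_s\|_\infty\le Ct^{-1/2}$. Hence $\beta_j=\bp_j^y-h(t,0)$ is $O(\theta)$. By \eqref{speeds},
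\[
\Pi_j\dot\bp_j^y-\Pi_jh_t(t,0)=\frac d{dt}(\Pi_j\beta_j)+O\big(\theta(w+q)\big)\simeq0 .
\]

It remains to pass from $\omega$ to $\bn$. At the midpoint of $[z_j,z_{j+1}]$ the frame $M$ differs from $M_j$ and from $M_{j+1}$ by $O(\delta_j)$, where $\delta_j=m|\log q_j|^{1/2}+q^{1/2}$. By \eqref{Mj} and \eqref{tilt},
\begin{gather*}
\omega_j\cdot\omega_{j+1}=\bn_j\cdot\bn_{j+1}+O(\delta_j),\\
M(z_j)\Pi_{\omega_j}\omega_{j+1}=\Pi_{\bn_j}\bn_{j+1}+O(\delta_j+\theta).
\end{gather*}
The same holds with the two loops exchanged. Since $q_j\delta_j\le C(m^2+q^{3/2})$, we get $\alpha_j\simeq\alpha_j(\bn)$ and $M(z_j)\eta_j\simeq\eta_j(\bn)$. Now apply Lemma~\ref{mod}.
\end{proof}

The next lemma concerns only ordinary differential equations.

\begin{lemma}\label{ode}
Let $z_j(t)$ be real and let $\omega_j(t)$ be unit vectors in a Euclidean space, $1\le j\le N$. Suppose that $q\to0$, $\dot z_j\simeq-\alpha_j$ and $\dot\omega_j\simeq\eta_j$. Then $tq_j\to j(N-j)/24$, the sum of the $z_j$ converges, and the $\omega_j$ have a common limit.
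\end{lemma}

\begin{proof}
Subtract the terms $\beta$ of \eqref{simeq} from $z_j$ and $\omega_j$, and normalize $\omega_j$. This changes $\alpha_j$ and $\eta_j$ by $O(\theta q)$, so we may assume $\beta=0$. The case $N=1$ is then clear. Let $N\ge2$.

We first show $q\le C/t$. For this step only, add to $z_j$ and $\omega_j$ the corresponding integrals $\int_t^\infty\gamma$. All errors become $o(q)$. As in \eqref{U} we then have $\dot U\le-cq^2$ and $|\dot q|\le Cq^2$. Since $U$ and $q$ tend to zero,
\[
q(t)\le C\int_t^\infty q^2\le CU(t)\le Cq(t).
\]
Thus $\dot U\le-cU^2$, and $q\le C/t$.

Back in the previous variables, all errors are now integrable and $p_j=tq_j$ is bounded. Put $d_j=j(N-j)/24$ and $\rho_j=c_jp_j-d_j$, with $\rho_0=\rho_N=0$. Since $12(d_{j+1}-2d_j+d_{j-1})=-1$, we have, up to integrable terms,
\[
\frac d{dt}\log p_j=\frac{12}t(\rho_{j+1}-2\rho_j+\rho_{j-1}).
\]
Consequently, again up to integrable terms,
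\begin{gather*}
\frac d{dt}\sum_{j=1}^{N-1}(c_jp_j-d_j\log p_j)=-\frac{\mathcal G}t,\\
\mathcal G=\sum_{j=1}^N\Big(12(\rho_j-\rho_{j-1})^2+\tfrac14|t\eta_j|^2\Big).
\end{gather*}
The differentiated sum is bounded below, so $\mathcal G/t$ is integrable. As $|\dot{\mathcal G}|$ is bounded by $C/t$ plus an integrable function, $\mathcal G\to0$.

Hence $c_jp_j\to d_j>0$, and both $c_j$ and $p_j$ are eventually bounded below by a positive constant. Induction on $j$ in the formula for $\eta_j$ gives $1-c_j^2\le C\mathcal G$. So $c_j\to1$ and $p_j\to d_j$. Finally
\[
\sum_j\alpha_j=0,\qquad\sum_j\eta_j=-4\sum_jq_j(1-c_j)(\omega_j+\omega_{j+1})=O(\mathcal G/t).
\]
Therefore $\sum z_j$ and $\sum\omega_j$ converge.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $d=2$. Then $\omega_j=\pm1$ is constant and $\eta_j=0$. Up to a fixed sign, $\tau_j$ is the derivative of the oriented angle from $\ee$ to $\ba_j$, so $\tau_j\simeq0$ by \eqref{tilt}. Lemmas~\ref{mod} and \ref{ode} give the asymptotics of the $z_j$ and show that all $\omega_j$ are equal. The rotation number is constant in time, and by Theorem~\ref{A} it equals $\pm\sum\omega_j=\pm N$.

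Let $y_0'\in L^1$. Then $\|h_s\|\le Ct^{-1/4}$. Since $\int_0^\infty|G_t'(s)|\,dt=\frac12$ for $s\ne0$, we have $\int_0^\infty|h_t(t,0)|\,dt\le\frac12\|y_0'\|_1$. By Proposition~\ref{space}, Lemma~\ref{ode} applies to $z_j$ and $\bn_j$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
By Theorem~\ref{B}, $z_j-(j-\frac{N+1}2)\log t$ converges for each $j$. So all loops leave every compact set, except for the middle one when $N$ is odd, and that one has a limiting position $z_j$ and direction $n_j$. Since $h(t,s)-h(t,0)\to0$ locally smoothly, the first two claims follow from Theorem~\ref{A}. If $y_0\to y_\pm$ at $\pm\infty$, then $h(t,0)\to\frac12(y_++y_-)$. The planar graph with $y_0(s)=\sin\log\log(10+s^2)$ has finite energy and $N=0$, and $h(t,0)=\sin\log\log t+o(1)$.
\end{proof}

\begin{remark}\label{drag}
The last term in Proposition~\ref{space} says that a moving axis drags the loops around it. This can go on forever. Let $d=3$ and identify $\ee^\perp$ with $\mathbb C$. Modify the ends of a borderline elastica to obtain a smooth curve with energy less than $16$, symmetric under reflection in a plane orthogonal to $\ee$, with $T_0=-\ee$ at its centre, and with $y_0=\eps|s-s_0|^{i}$ far from the centre $s_0$.

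By uniqueness the symmetry persists, so $T=-\ee$ at the centre for all times. Hence $N=1$. By scaling, $\|h_s\|\le Ct^{-1/4}$ and $h_t(t,0)=a\,t^{-1+i/2}+O(t^{-3/2})$, where $a=\frac{i\eps}2\int G_1(s)|s|^i\,ds\ne0$. If $\bn_1$ converged, Proposition~\ref{space} would give $\Pi_1(h(2t,0)-h(t,0))\to0$, with $\Pi_1$ tending to the projection onto a line in $\ee^\perp$. This is impossible, so $n_1(t)$ has no limit.
\end{remark}

\section{Generic curves in higher codimension}\label{s7}

Let $d\ge3$. The essential spectrum of $J_{\omega Q}$ is that of $\partial_s^4-\partial_s^2$, namely $[0,\infty)$. For $u$ with values in $\omega^\perp$, Appendix~\ref{a2} gives
\[
\langle J_{\omega Q}u,u\rangle=\int|u''|^2+(1-\tfrac32Q^2)|u'|^2 .
\]
Derivatives of test functions are dense in $H^1$, and $\int Q'^2+(1-\frac32Q^2)Q^2=-\int Q^4$. Hence $J_{\omega Q}$ has an eigenvalue $-\lambda_0<0$, with a normalized eigenfunction $\psi_\omega$. Fix $\lambda\in(0,\lambda_0)$ such that $-\lambda$ is not in the spectrum. The argument of Lemma~\ref{inv} shows that along any flow, for large $t$,
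\begin{equation}\label{gap}
\|u\|_{H^4}\le C\|(J_k+\lambda)u\| .
\end{equation}

\begin{lemma}\label{cone}
Let $f$ be a flow and let $\delta>0$ be small. There is $\eps>0$ with the following property. Let $t_0$ be large, and let $\bar f$ be a flow with $\E(\bar f_0)\le\E(f_0)+1$ and $\|v\|_{H^4}+\|\bar v\|_{H^4}\le\eps$ for $t\ge t_0$. Put $\hat k=\bar k-k$ and $\hat v=\bar v-v$. Then
\[
\mathcal Q=-\langle(J_k+\lambda)\hat v,\hat v\rangle-\delta\|\hat k\|^2
\]
satisfies $\mathcal Q(t_0)\le0$.
\end{lemma}

\begin{proof}
Let $Z=\|\hat k\|+\|\hat v\|_{H^4}$. The formula for $v(k)$ gives $\|\hat k\|_{H^2}\le CZ$. By \eqref{keq} and \eqref{veq},
\[
\|\hat k_t\|\le C\|\hat v\|_{H^4}+C\eps Z,\qquad\|\hat v_t+J_k\hat v\|+\|\dot J_k\hat v\|\le C\eps Z .
\]
Therefore
\[
\dot{\mathcal Q}-2\lambda\mathcal Q\ge2\|(J_k+\lambda)\hat v\|^2+2\lambda\delta\|\hat k\|^2-C\delta\|\hat k\|\|\hat v\|_{H^4}-C\eps Z^2 .
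\]
By \eqref{gap} this is nonnegative if first $\delta$ and then $\eps$ are small. Since $\mathcal Q$ is bounded, it cannot be positive at $t_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
By Theorem~\ref{A}, $N\le N_0$ holds if and only if $\E(f(t))<8N_0+8$ for some $t$. This is an open condition on $f_0$. In particular $\{N=0\}$ is open.

Suppose it is not dense. Choosing the least value of $N$ on an open set that misses $\{N=0\}$, we find a nonempty open set on which $N$ is constant and positive. It contains a curve $f_0$ with $T_0-\ee\in C_c^\infty$. Fix $\delta$ small and then $t_0$ large. For $\bar f_0$ near $f_0$, the remaining dissipation $\E(\bar f(t_0))-8N$ is small. So Lemma~\ref{cone} applies, by \eqref{small}.

Let $\phi\in C_c^\infty(\R;\R^{d-1})$. The curve with curvature $k_0+a\phi$ that agrees with $f_0$ near $-\infty$ ends in a ray. Let $\chi\in C_c^\infty(1,2)$ have integral one, and let $R$ be large. Adding $bR^{-1}\chi(s/R)$ to the curvature moves the direction of the ray along the great circle with initial velocity $Mb$. So for small $a$ there is a smooth $b(a)$, independent of $R$ and with $b(0)=0$, that restores the direction $\ee$. These curves tend to $f_0$ in $\X$ as $a\to0$. The derivative of their curvatures at $a=0$ tends to $\phi$ in $L^2$ as $R\to\infty$.

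Let $\mathcal S:L^2\to H^4$ be the derivative of $k(0)\mapsto k(t_0)$ at $k_0$. Divide $\mathcal Q(t_0)\le0$ by $a^2$, let $a\to0$, and then let $R\to\infty$. With $k=k(t_0)$ we obtain
\begin{equation}\label{lin}
-\langle(J_k+\lambda)L_ku,L_ku\rangle-\delta\|u\|^2\le0
\end{equation}
for all $u$ in the range of $\mathcal S$. This range is dense in $H^4$ by Appendix~\ref{a3}, and the quadratic form is continuous on $H^4$. So \eqref{lin} holds for all $u\in H^4$.

Take $u=(R_{\omega Q}\psi_\omega)(\cdot-z_1)$ with $\omega=\omega_1(t_0)$. By Lemma~\ref{J}, $L_{\omega Q}R_{\omega Q}\psi_\omega=\lambda_0\psi_\omega$. As $t_0\to\infty$, the left-hand side of \eqref{lin} is therefore at least $\lambda_0^2(\lambda_0-\lambda)-C\delta-o(1)$. This is positive, a contradiction.
\end{proof}

\appendix
\section{Technical proofs}

\subsection{Proof of Proposition~\ref{exist}}\label{a1}

Write \eqref{keq} as $k_t+k''''=\mathcal N(k)$. The map $\mathcal N$ is a finite sum of multilinear terms. Use $\|\xi_k[u]\|_\infty\le\|k\|\|u\|$, $\|\Omega_k[u]\|_\infty\le C\|k'\|\|u\|$ and the Gagliardo--Nirenberg inequalities. They bound each term in $L^2$, as a function of its arguments $k_i$, by
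\[
C\prod_i\|k_i\|^{1-\theta_i}\|k_i\|_{H^3}^{\theta_i},\qquad\sum_i\theta_i\le1 .
\]
On a ball for the norm $\sup_{0<t\le\tau}(\|k\|+t^{3/4}\|k\|_{H^3})$ we thus have $\|\mathcal N(k)\|\le Ct^{-3/4}$, and the Duhamel map has Lipschitz constant $C\tau^{1/4}$. It has a unique fixed point for some $\tau$ that depends only on a bound for $\|k(0)\|$. The fixed point depends smoothly on $k(0)$.

Duhamel's formula gives $\|k\|_{H^l}\le C_lt^{-l/4}$ for real $0\le l<4$. Since $\mathcal N:H^{l+3}\to H^l$ is a continuous polynomial map, iteration gives smoothness for $t>0$. The bounds at time $\tau$ depend only on the bound for $\|k(0)\|$, and smooth data stay smooth up to $t=0$. Taking $l=18/5$ shows that $\|v\|_{H^1}$, $\|v\|_{W^{1,\infty}}$ and the coefficients of \eqref{framet} are $O(t^{-9/10})$.

By \eqref{keq}, the equations \eqref{frames} and \eqref{framet} have a common solution $(T,M)$ for $t>0$. It converges uniformly as $t\downarrow0$ to a frame with curvature $k(0)$. After a fixed orthogonal transformation this is the frame of $f_0$. Set $f=f_0+\int_0^t(Mv+\xi T)$. Then $f_s=T$. Since $\|T_t\|$ is integrable, $T-\ee$ is continuous in $H^1$. Since $f_t\to0$ as $s\to-\infty$, the normalization of $x$ persists.

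Integration by parts gives
\[
\frac d{dt}\frac12\|k\|^2=\langle k-v,v\rangle,\qquad\frac d{dt}\frac12\|T-\ee\|^2=-\langle k,v\rangle .
\]
The sum is the energy identity. It bounds $\|k\|$, so the solution is global, and restarting gives the uniform estimates. If initial curves converge in $\X$, their frames can be chosen to converge locally uniformly, and then their curvatures converge in $L^2$. The second identity gives the continuity of $\E(f(t))$. Finally, every solution in the smooth class yields a solution of \eqref{keq}, which proves uniqueness.\qed

\subsection{Proof of Lemma~\ref{J}}\label{a2}

We have $L_kk'=v'$, and $L_k(\Omega k)=\Omega v$ for constant skew $\Omega$. By the product rule, $L_kR_ku-\xi_k[u]v'-\Omega_k[u]v$ equals
\[
L_k(u''+|k|^2u)-2(k\cdot u)k''-(k\cdot u)'k'-2(k'\wedge u)k'-(k'\wedge u)'k .
\]
Expanding, this is $-u''''+(\mathsf Au')'+\mathsf Bu'+\frac32\mathsf B'u+\mathsf Cu$, where
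\begin{align*}
\mathsf A&=(1-\tfrac32|k|^2)I-kk^\top,\qquad\mathsf B=k\wedge k',\\
\mathsf C&=(|k|^2-\tfrac12|k|^4-k\cdot k'')I-|k|^2kk^\top-3k'k'^\top-\tfrac32(k''k^\top+kk''^\top).
\end{align*}
The matrices $\mathsf A$ and $\mathsf C$ are symmetric and $\mathsf B$ is skew. So
\[
J_ku=u''''-(\mathsf Au')'-\mathsf Bu'-\tfrac12\mathsf B'u-\mathsf Cu
\]
is symmetric. Since $\mathsf B'=v\wedge k$, the identity follows. For $k=\omega Q$ we have $\mathsf B=0$, and $\mathsf C$ vanishes on $\omega^\perp$.\qed

\subsection{The linearized flow has dense range}\label{a3}

Let $k$ be smooth on $[0,t_0]$ with values in every $H^l$. Let $\mathcal S(t,t')$ be the evolution operator of $u_t+u''''=D\mathcal N(k)u$. The operator $D\mathcal N(k)$ is a sum of differential operators of order at most two with smooth bounded coefficients, and of terms $a\int_{-\infty}^sb\,\partial_s^iu$ with $i\le2$ and $a,b$ in every $H^l$. Its adjoint is therefore bounded from $H^2$ to $L^2$.

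Put $\mathcal A=1+\partial_s^4$. After reversing time, a solution of the adjoint equation satisfies $\|\psi_t+\mathcal A\psi\|^2\le C\langle\mathcal A\psi,\psi\rangle$. While $\psi\ne0$, the quotient $\Gamma=\langle\mathcal A\psi,\psi\rangle/\|\psi\|^2$ obeys
\[
\dot\Gamma\le\frac{\|\psi_t+\mathcal A\psi\|^2}{\|\psi\|^2}\le C\Gamma,\qquad\frac d{dt}\log\|\psi\|\ge-C\Gamma .
\]
So $\psi$ cannot reach zero in finite time. Hence $\mathcal S(t',0)$ has dense range in $L^2$ for each $t'<t_0$.

Since $\mathcal S(t_0,t'):L^2\to H^4$ is bounded, the closure in $H^4$ of the range of $\mathcal S(t_0,0)$ contains $\mathcal S(t_0,t')\phi$ for every $\phi\in C_c^\infty$. Letting $t'\uparrow t_0$, we see that it contains $\phi$.\qed

\begin{thebibliography}{99}
\bibitem{AN} S. Agmon, L. Nirenberg, Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space, \emph{Comm. Pure Appl. Math.} 20 (1967).
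\bibitem{CMY} R. C\^ote, Y. Martel, X. Yuan, Long-time asymptotics of the one-dimensional damped nonlinear Klein--Gordon equation, \emph{Arch. Ration. Mech. Anal.} 239 (2021).
\bibitem{DPS} A. Dall'Acqua, P. Pozzi, A. Spener, The \L ojasiewicz--Simon gradient inequality for open elastic curves, \emph{J. Differential Equations} 261 (2016).
\bibitem{DKS} G. Dziuk, E. Kuwert, R. Sch\"atzle, Evolution of elastic curves in $\R^n$: existence and computation, \emph{SIAM J. Math. Anal.} 33 (2002).
\bibitem{Henry} D. Henry, \emph{Geometric Theory of Semilinear Parabolic Equations}, Lecture Notes in Math. 840, Springer, 1981.
\bibitem{LP} J. Langer, R. Perline, Curve motion inducing modified Korteweg--de Vries systems, \emph{Phys. Lett. A} 239 (1998).
\bibitem{Lin} C.-C. Lin, $L^2$-flow of elastic curves with clamped boundary conditions, \emph{J. Differential Equations} 252 (2012).
\bibitem{MP} C. Mantegazza, M. Pozzetta, The \L ojasiewicz--Simon inequality for the elastic flow, \emph{Calc. Var. Partial Differential Equations} 60 (2021).
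\bibitem{MZ} F. Merle, H. Zaag, Existence and classification of characteristic points at blow-up for a semilinear wave equation in one space dimension, \emph{Amer. J. Math.} 134 (2012).
\bibitem{MR} T. Miura, F. Rupp, A new energy method for shortening and straightening complete curves, arXiv:2504.03621.
\bibitem{NT} M. Nara, M. Taniguchi, The condition on the stability of stationary lines in a curvature flow in the whole plane, \emph{J. Differential Equations} 237 (2007).
\bibitem{NO} M. Novaga, S. Okabe, Curve shortening-straightening flow for non-closed planar curves with infinite length, \emph{J. Differential Equations} 256 (2014).
\bibitem{OW} F. Otto, M. G. Westdickenberg, Relaxation to equilibrium in the one-dimensional Cahn--Hilliard equation, \emph{SIAM J. Math. Anal.} 46 (2014).
\bibitem{RS} F. Rupp, A. Spener, Existence and convergence of the length-preserving elastic flow of clamped curves, \emph{J. Evol. Equ.} 24 (2024).
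\end{thebibliography}

\end{document}
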